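\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\divg}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dv}{\mathsf d}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title{Global regularity of the three-dimensional compressible Navier--Stokes--Fourier system with density-independent viscosities and large initial data}
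\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the compressible Navier--Stokes--Fourier system on $\T^3$ has a unique global strong solution for every $H^3$ datum with positive density and temperature, under the following constitutive laws. The viscosities are $\mu=\mu_0\theta^\alpha$ and $\lambda=\lambda_0\theta^\alpha$ with $\frac13<\alpha<\frac12$, the heat conductivity is constant, the pressure is $R\varrho\theta+a\varrho^\gamma$, and $\gamma$ and $\lambda_0/\mu_0$ exceed two numbers that depend on $\alpha$ alone. No smallness or symmetry of the data is assumed. The system contains no capillarity, no mass diffusion and no density-dependent transport coefficient. The proof rests on two facts. The elastic pressure generates a dissipation of size $\gamma^2\lambda|\divg u|^4$ in the estimate of the material derivatives. Viscous heating, in turn, yields the inequality
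$$\int\mu|\nabla u|^4\le K(\alpha)\int\mu|\divg u|^4+\text{inertial terms},$$
which needs neither an upper bound nor a modulus of continuity for the viscosity.
\end{abstract}

\section{Introduction}

The motion of a viscous, compressible and heat-conducting fluid is described by the Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\begin{cases}
\varrho_t+\divg(\varrho u)=0,\\
(\varrho u)_t+\divg(\varrho u\otimes u)+\nabla P=\divg\mathbb S,\\
c_v\big((\varrho\theta)_t+\divg(\varrho\theta u)\big)+\theta\,\partial_\theta P\,\divg u=\kappa\Delta\theta+\mathbb S:\mathbb Du .
\end{cases}
\end{equation}
The unknowns are the density $\varrho$, the velocity $u$ and the absolute temperature $\theta$. The viscous stress is Newtonian, $\mathbb S=2\mu\,\mathbb Du+\lambda\divg u\,\I$, where $\mathbb Du$ is the symmetric part of $\nabla u$. We consider the constitutive laws
\begin{equation}\label{laws}
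P=R\varrho\theta+a\varrho^\gamma,\qquad \mu=\mu_0\theta^\alpha,\qquad\lambda=\lambda_0\theta^\alpha,
\end{equation}
where $R,a,\mu_0,\lambda_0,c_v,\kappa$ are positive constants. This pressure and the internal energy $c_v\theta+\frac a{\gamma-1}\varrho^{\gamma-1}$ satisfy Gibbs' relation. Such a splitting into a thermal and an elastic part is standard in the theory of weak solutions \cite{Fe1,MV}.

Smooth solutions of systems of the form \eqref{NSF} exist locally in time, as was first shown by Nash \cite{Na}. For constant coefficients they are global in one space dimension (Kazhikhov and Shelukhin \cite{KS}), near a constant state (Matsumura and Nishida \cite{MN}), and for small energy (Huang and Li \cite{HL}, following Hoff \cite{Ho}). For large data in three dimensions, global weak solutions were constructed by Lions \cite{Li} for barotropic flows. Feireisl \cite{Fe1,Fe2} treated heat-conducting flows, including temperature-dependent viscosities. Whether large smooth solutions stay smooth depends on the constitutive laws. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed imploding barotropic flows with constant viscosities.

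The known multi-dimensional regularity theorems for arbitrary data use coefficients that depend on the density. In two dimensions, Vaigant and Kazhikhov \cite{VK} assumed a constant shear viscosity and a bulk viscosity that grows with $\varrho$. See Lei and Song \cite{LS} for a recent heat-conducting version. In three dimensions, Huang, Meng and Zhang \cite{HMZ} proved global regularity for the barotropic Navier--Stokes--Korteweg system with viscosity proportional to $\varrho$ and a matching quantum capillarity. Their theorem has been extended to the whole space \cite{HGL}, to far-field vacuum \cite{GHL}, to bounded domains \cite{LLZ}, and to other power laws \cite{GHMZ,HLZ}. For small viscosity exponents the same family admits implosions \cite{GH}. In these works an algebraic relation between capillarity and viscosity turns the continuity equation into a parabolic equation. Without capillarity, the three-dimensional problem for general large data was left open; see the discussion in \cite{GHMZ}.

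A different regularizing mechanism is present in \eqref{NSF}--\eqref{laws}: strong shear heats the fluid, and hot fluid is more viscous. The closest earlier work on this mechanism is by Tarfulea \cite{Ta}. For two model problems he proved a large-data bound on a temperature-weighted enstrophy. He assumed that conductivity dominates viscosity and, in the incompressible model, that the temperature is a Muckenhoupt weight. Weights of this kind also appear in the work of Li and Yang \cite{LY} on the thermistor problem. Global strong solutions are known when the viscosity is made large from the start. Mucha and \'Swierczewska-Gwiazda \cite{MS} treated incompressible fluids at high initial temperature. Li, Lu and Shang \cite{LLS} treated compressible fluids whose initial density and temperature are comparable to large constants.

We show that viscous heating, together with a stiff elastic pressure, prevents all singularities in three dimensions, whatever the data. We prescribe
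\begin{equation}\label{data}
(\varrho,u,\theta)(x,0)=(\varrho_0,u_0,\theta_0)(x),\qquad x\in\T^N=\mathbb R^N/\mathbb Z^N .
\end{equation}

Integrals and function spaces without a specified domain refer to the torus, and we omit $dx$. We write $\norm{\cdot}_s$ for the $L^s$ norm, $\fint$ for an average, and $\dot\varphi=\varphi_t+u\cdot\nabla\varphi$. Two kinds of constants must be kept apart. The letter $K$ denotes constants that depend \emph{only on $\alpha$}. The letter $C$ denotes constants that may also depend on the other parameters, on the initial data, and on the time $T^*$ introduced in Section~\ref{sec2}.

\begin{thm}\label{main}
Let $N=2$ or $N=3$, and let $\frac13<\alpha<\frac12$. There are numbers $\gamma_*$ and $\Lambda_*$, depending only on $\alpha$, with the following property. Let $R,a,\mu_0,c_v,\kappa>0$ be arbitrary, and assume that
\begin{equation}\label{hyp}
\gamma\ge\gamma_*,\qquad\lambda_0\ge\Lambda_*\mu_0 .
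\end{equation}
Then for all initial data with
$$(\varrho_0,u_0,\theta_0)\in H^3,\qquad\inf\varrho_0>0,\qquad\inf\theta_0>0,$$
problem \eqref{NSF}--\eqref{data} has a unique global strong solution. For every $T<\infty$ it satisfies
\begin{equation}\label{class}
\begin{cases}
C(T)^{-1}\le\varrho,\theta\le C(T)\quad\text{on }\T^N\times[0,T],\\
\varrho\in C([0,T];H^3),\quad\varrho_t\in C([0,T];H^2),\\
u,\theta\in C([0,T];H^3)\cap L^2(0,T;H^4),\\
u_t,\theta_t\in C([0,T];H^1)\cap L^2(0,T;H^2).
\end{cases}
\end{equation}
\end{thm}

\begin{rmk}
Condition \eqref{hyp} restricts the fluid and not the data. In particular $\mu_0$, $\lambda_0$, $\kappa$ and $a$ may all be arbitrarily small. This distinguishes Theorem~\ref{main} from \cite{MS,LLS}, and from the theorem of Danchin and Mucha \cite{DM}, where the bulk viscosity is large in terms of the data. We know of no earlier regularity theorem for arbitrary data that concerns a three-dimensional compressible Newtonian fluid with transport coefficients independent of the density.
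\end{rmk}

\begin{rmk}
In contrast with \cite{HMZ,GHMZ}, no algebraic identity between the coefficients is needed, and the continuity equation remains hyperbolic. We obtain the pointwise bounds for $\varrho$ before any derivative of $\varrho$ is estimated.
\end{rmk}

\begin{rmk}
We have not computed $\gamma_*$ and $\Lambda_*$. The values given by the proof are large, and we do not claim that they cover a particular real fluid. The ideal gas $a=0$, the Stokes relation $3\lambda+2\mu=0$, exponents $\alpha\ge\frac12$ and temperature-dependent conductivities are not covered.
\end{rmk}

The proof has three steps. The first is an elliptic estimate at a fixed time. Up to inertial terms, $\theta$ is superharmonic. Below a variable length scale, this makes $\mu$ a Muckenhoupt weight and gives a favorable sign in the second-order estimate for the Stokes system. Above that scale, the heat production bounds the strain directly. Together these facts give the inequality displayed in the abstract.

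In the second step we differentiate the momentum and energy equations along particle paths, as in Hoff \cite{Ho}. We combine $\varrho|\dot u|^2$ with $\frac\alpha2\varrho\dot\theta^2/\theta$. The mixed terms created by the variation of the viscosity then cancel, and what remains is dissipative because $\alpha<\frac12$. The pressure contributes a positive term of size $\gamma^2\lambda|\divg u|^4$, up to an error involving the effective viscous flux. This error is small when $\lambda_0/\mu_0$ is large. When $\gamma$ is large, the first step allows the positive term to absorb all quartic terms. The outcome is a \emph{linear} differential inequality, whose coefficient is integrable in time because $\alpha>\frac13$.

In the third step we deduce pointwise bounds for the density and the temperature, and then the $H^3$ bound.

Section~\ref{sec2} contains the basic estimates. Sections~\ref{sec3} and~\ref{sec4} carry out the first two steps, and Sections~\ref{sec5} and~\ref{sec6} the third. Section~\ref{sec7} concludes the proof.

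\section{Energy estimates and lower bound for the temperature}\label{sec2}

Until Section~\ref{sec7} we take $N=3$. Measure temperature, time and density in the units defined by $\theta_*^\alpha=\kappa/(c_v\mu_0)$, $t_*=(c_v\theta_*)^{-1/2}$ and $\varrho_*=\kappa t_*/c_v$. This changes $R$ and $a$, and reduces the problem to
$$c_v=\kappa=1,\qquad\mu=\theta^\alpha,\qquad\lambda=\Lambda\mu,\qquad\Lambda=\lambda_0/\mu_0 .$$
We always assume $\Lambda\ge1$.

The local theory of symmetric hyperbolic--parabolic systems \cite{Ka,Se} gives a unique solution in the class \eqref{class} on a maximal interval $[0,T^*)$. Its lifespan is bounded below in terms of the $H^3$ norm of the data and the lower bounds of $\varrho_0$ and $\theta_0$. We suppose that $T^*<\infty$, take any $T<T^*$, and prove estimates independent of $T$. The equations give $u_{tt},\theta_{tt}\in L^2(0,T;L^2)$, which together with \eqref{class} justifies the computations below for almost every $t$.

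We use the notation
\begin{gather*}
L=(\partial_ju_i)_{i,j},\qquad D=\tfrac12(L+L^\top),\qquad A=\tfrac12(L-L^\top),\qquad\dv=\divg u,\\
p=a\varrho^\gamma,\qquad\pi=R\varrho\theta,\qquad\xi=\dot\theta/\theta,\qquad\beta=\nabla\log\theta,\\
G=(2\mu+\lambda)\dv-P,\qquad\Sigma=2\mu(D-\dv\I)+G\I,\qquad H=2\mu|D|^2+\lambda\dv^2 .
\end{gather*}
Thus $G$ is the effective viscous flux, $\Sigma$ is the total stress, and $H$ is the heat production. The momentum and energy equations read
\begin{equation}\label{ell}
\divg\Sigma=f:=\varrho\dot u,\qquad-\Delta\theta=H-g,\quad\text{where } g:=\varrho\theta(\xi+R\dv).
\end{equation}
The first of these can also be written as
\begin{equation}\label{flux}
\nabla G-\curl(\mu\curl u)=F:=f-2(L^\top-\dv\I)\nabla\mu .
\end{equation}

Fix $\sigma=\sigma(\alpha)$ with $0<\sigma\le\min\{\frac1{20},\frac{1-2\alpha}2\}$, and put $n=3(1-\sigma)$. We take $\sigma$ so small that
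\begin{subequations}
\begin{align}
\frac{1-\alpha+\sigma}n+2\sigma&\le\frac29,\label{c1}\\
\frac{4-3\alpha}n+4\sigma&\le1,\label{c2}\\
\frac{1-2\alpha}3+\frac2{3n}+2\sigma&\le\frac13,\label{c3}\\
1-\alpha+3\sigma&\le\frac23 .\label{c4}
\end{align}
\end{subequations}
This is possible because for $\sigma=0$ each inequality is strict precisely when $\alpha>\frac13$. We always assume $\gamma\ge1/\sigma$.

Conservation of mass and of total energy gives the first estimate.

\begin{prop}
We have $\int\varrho=\int\varrho_0$ and
\begin{equation}\label{energy}
\sup_{0\le t\le T}\Big(\int(\varrho|u|^2+\varrho\theta+\varrho^\gamma)+\norm{\varrho}_{1/\sigma}\Big)\le C .
\end{equation}
\end{prop}

Writing $\int\varrho y=\int\varrho\,(y-\int y)+\int\varrho\int y$, we deduce the Poincar\'e inequality
\begin{equation}\label{poinc}
\norm y_6\le C\big(\norm{\nabla y}_2+\norm{\varrho y}_1\big).
\end{equation}
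We shall also use
\begin{equation}\label{cool}
H-\pi\dv\ge\lambda\dv^2-\pi\dv\ge-C\varrho^2\theta^{2-\alpha}.
\end{equation}

The next bound is in the spirit of Mellet and Vasseur \cite{MV}.

\begin{prop}\label{lowtemp}
There is a constant $\underline\theta>0$, independent of $T$, such that $\theta\ge\underline\theta$ on $\T^3\times[0,T]$.
\end{prop}

\begin{proof}
The function $z=1+\theta^{\alpha-1}$ is decreasing and convex in $\theta$. By \eqref{cool},
$$\varrho\dot z-\Delta z\le C\varrho^2 .$$
In particular $\int\varrho z\le C$. Let $l\ge2$ and $y=z^{l/2}$. Multiplying by $lz^{l-1}$, we get
$$\frac d{dt}\int\varrho y^2+2\norm{\nabla y}_2^2\le Cl\int\varrho^2y^2\le Cl\norm\varrho_6^{3/2}\norm{\varrho y}_1^{1/2}\norm y_6^{3/2}\le\norm{\nabla y}_2^2+Cl^4\norm{\varrho y}_1^2 .$$
Hence $M_l=\max\{\norm{z(0)}_\infty^l,\sup_{t\le T}\int\varrho z^l\}$ satisfies $M_l\le Cl^4M_{l/2}^2$. Moser's iteration along $l=2^i$ gives $M_l^{1/l}\le C$. Since $\varrho>0$, it follows that $z\le C$.
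\end{proof}

From now on, powers of $\theta$ may be increased at the cost of a constant $C$. Set
$$\Theta(t)=1+\norm{\theta(t)}_n .$$

\begin{prop}\label{Theta}
We have $\displaystyle\int_0^T\Theta^{1-\sigma}\,dt\le C$.
\end{prop}

\begin{proof}
Let $y=\theta^{(1-\sigma)/2}$. Multiply the energy equation by $\theta^{-\sigma}$ and use \eqref{cool}. This gives
$$\frac{4\sigma}{1-\sigma}\norm{\nabla y}_2^2\le\frac d{dt}\int\varrho y^2+C\int\varrho^{\frac43}(\varrho\theta)^{\frac23}\theta^{\frac43-\alpha-\sigma}\le\frac d{dt}\int\varrho y^2+C\Theta^{\frac43-\alpha-\sigma},$$
where H\"older's inequality applies by \eqref{c2}. By \eqref{energy} and \eqref{poinc} we have $\int\varrho y^2\le C$ and $\Theta^{1-\sigma}\le C(1+\norm{\nabla y}_2^2)$. Since $\frac43-\alpha<1$, Young's inequality and integration in time finish the proof.
\end{proof}

\section{Weighted estimates for the velocity gradient}\label{sec3}

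This section does not involve time. Define exponents $\frac32<q<s_0,s_3,s_4$ by
$$\frac1q=\frac23-\sigma,\qquad\frac1{s_0}=\frac23-2\sigma,\qquad\frac m{2s_m}+\frac\alpha n=1\quad(m=3,4).$$

\begin{prop}\label{key}
Let $u,\theta\in C^{2,1/2}(\T^3)$ with $\theta>0$, and put $\mu=\theta^\alpha$. Let $G\in C^1$, and let $f$ and $k$ be continuous. Assume that
\begin{equation}\label{keyhyp}
\divg\big(2\mu(D-\dv\I)\big)+\nabla G=f,\qquad-\Delta\theta\ge\mu(|D|^2-k),\qquad\theta^{\frac{1-3\alpha}2}|f|\le k .
\end{equation}
Put $\cB_m=\int\mu|\dv|^m+\norm\theta_n^\alpha\norm k_{s_m}^{m/2}$. Then
\begin{equation}\label{key1}
\int\mu|L|^m\le K\cB_m\qquad(m=3,4).
\end{equation}
Moreover, there is a function $W\ge0$ such that
\begin{equation}\label{key2}
\int|G||L|^2\le K\cB_3+\int|G|W,\qquad\norm W_s\le K\norm k_s\quad(s=s_0,s_3,s_4).
\end{equation}
\end{prop}

Functions are extended periodically to $\mathbb R^3$. We write $M$ for the uncentered maximal operator over open balls, $M_s\varphi=(M|\varphi|^s)^{1/s}$, and $\varphi_Q=\fint_Q\varphi$. Dyadic cubes are the half-open dyadic subcubes of $[0,1)^3$. We use three classical results. Their constants depend only on the exponents and, in (T3), on the constant in the hypothesis.

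\begin{itemize}
\item[(T1)] \emph{Weak Harnack inequality} \cite[Theorem 8.18]{GT}. Let $B$ be a ball of radius $r$. If $\frac14\le c(x)\le1$, $y\ge0$ and $-\divg(c\nabla y)\ge-k$ in $4B$, then for $1\le s<3$,
$$\Big(\fint_By^s\Big)^{1/s}\le K\inf_By+Kr^2\Big(\fint_{4B}|k|^q\Big)^{1/q}.$$

\item[(T2)] \emph{Inequalities of Bogovskii, Ne\v cas and Korn} (see \cite[Chapter III]{Ga} for the first two). Let $Q$ be a ball or a cube and $1<s<\infty$. Every $\varphi\in L^s(Q)$ with mean zero equals $\divg z$ for some $z\in W_0^{1,s}(Q)$ with $\norm{\nabla z}_{L^s(Q)}\le K\norm\varphi_{L^s(Q)}$. By duality, $\norm{\varphi-\varphi_Q}_{L^s(Q)}\le K\norm{\nabla\varphi}_{\dot W^{-1,s}(Q)}$. Also $\norm{A-A_Q}_{L^2(Q)}\le K\norm D_{L^2(Q)}$.

\item[(T3)] \emph{Fefferman--Stein inequality} \cite{FS}, in its local form with an $A_\infty$ weight (see \cite[Chapters 6 and 7]{Du}). Let $Q_0$ be a dyadic cube, and let $w>0$ satisfy $(\fint_Qw^2)^{1/2}\le K\fint_Qw$ for all dyadic $Q\subset Q_0$. For bounded $\varphi$ and $1<s<\infty$,
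$$\int_{Q_0}|\varphi-\varphi_{Q_0}|^sw\le K\int_{Q_0}(\varphi^\sharp)^sw,\qquad\varphi^\sharp(x)=\sup_{x\in Q\subset Q_0}\fint_Q|\varphi-\varphi_Q|,$$
where the supremum is over dyadic cubes.
\end{itemize}

Set $V=k\theta^{\alpha-1}$ and $k_*=M_qk$. By \eqref{keyhyp} and concavity,
\begin{equation}\label{super}
-\Delta\theta+V\theta\ge0,\qquad-\Delta\theta^{1-\alpha}\ge(1-\alpha)(|D|^2-k),\qquad|f|\le\mu V^{1/2}k^{1/2}.
\end{equation}
For a dyadic cube $Q$ of side $r$, let $B\supset Q$ be the concentric ball of radius $r$. We call $Q$ \emph{good} if
$$r<1\qquad\text{and}\qquad r^{2-3/q}\norm V_{L^q(8B)}\le\delta,$$
and \emph{bad} otherwise. The small number $\delta=\delta(\alpha)$ is fixed in the next two proofs. This choice of scale resembles the critical radius of a Schr\"odinger potential in Shen \cite{Sh1}. All sufficiently small cubes are good, and dyadic subcubes of good cubes are good.

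\begin{lema}\label{cubes}
If $Q$ is bad, then
\begin{equation}\label{bad}
\fint_Q|D|^2\le K\inf_Qk_* .
\end{equation}
If $Q$ is good and $\underline\mu=\inf_{2B}\mu$, then
\begin{equation}\label{good}
\Big(\fint_{2B}\mu^6\Big)^{1/6}\le K\underline\mu,\qquad r\Big(\fint_{2B}|f|^{6/5}\Big)^{5/6}\le K\underline\mu\,\inf_Qk_*^{1/2}.
\end{equation}
\end{lema}

\begin{proof}
Let $w=\theta^{1-\alpha}$. Integrating the second inequality in \eqref{super} over $\T^3$ gives $\int|D|^2\le\int k$. This proves \eqref{bad} for $r=1$. If $Q$ is bad and $r<1$, the definition gives $\inf_{8B}w\le Kr^2\inf_Qk_*$. Since $-\Delta w\ge-k$, (T1) yields $\fint_{8B}w\le Kr^2\inf_Qk_*$. Testing the second inequality in \eqref{super} with a cutoff function, we obtain
$$\fint_B|D|^2\le Kr^{-2}\fint_{2B}w+K\fint_{2B}k\le K\inf_Qk_* .$$

Now let $Q$ be good. Let $\chi$ solve $-\Delta\chi+V\chi=0$ in $8B$, with $\chi=1$ on the boundary. Then $0\le\chi\le1$ and $-\Delta(1-\chi)\le V$. Hence $1-\chi\le K\delta\le\frac12$ if $\delta$ is small. Moreover,
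$$-\divg\big(\chi^2\nabla(\theta/\chi)\big)=\chi(-\Delta\theta+V\theta)\ge0 .$$
The first bound in \eqref{good} follows from (T1) on $2B$ with $s=6\alpha<3$. The second follows from the first, the last inequality in \eqref{super}, and H\"older's inequality, because $\frac16+\frac1q<\frac56$.
\end{proof}

\begin{lema}\label{RH}
Let $Q$ be good. Suppose that $v\in H^1(2B)$ has constant divergence and that $\divg(2\mu\,\mathbb Dv)+\nabla\Pi=0$ in $2B$. Then
$$\Big(\fint_B|\sqrt\mu\,\mathbb Dv|^6\Big)^{1/6}\le K\Big(\fint_{2B}\mu|\mathbb Dv|^2\Big)^{1/2}.$$
\end{lema}

\begin{proof}
By interior regularity, $v\in H^3_{\rm loc}(2B)$. Normalize $\Pi$ to have mean zero on $2B$, and put
$$E=\mathbb Dv,\qquad S=(\mu|E|^2+\Pi^2/\mu)^{1/2}.$$
Let $\phi\in C^2_c(2B)$, and test the equation with $\phi^2\Delta v$. Since $\divg\Delta v=0$ and $-2E:\Delta E=2|\nabla E|^2-\Delta|E|^2$, we find
\begin{align*}
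\int\phi^2\big(2\mu|\nabla E|^2-|E|^2\Delta\mu\big)={}&\int(2\mu E+\Pi\I):(\Delta v\otimes\nabla\phi^2)\\
&-\int\nabla\phi^2\cdot\big(\mu\nabla|E|^2-|E|^2\nabla\mu\big).
\end{align*}
Here $\Delta v=2\divg E$. By \eqref{super},
$$-\Delta\mu\ge\alpha\mu\big((1-\alpha)|\beta|^2-V\big).$$
Young's inequality therefore gives
\begin{equation}\label{cacc}
\int\mu\phi^2\big(|\nabla E|^2+|\beta|^2|E|^2\big)\le K\int\big(|\nabla\phi|^2+V\phi^2\big)S^2 .
\end{equation}
The equation shows that $|\nabla\Pi|\le K\mu(|\nabla E|+|\beta||E|)$. So the right side of \eqref{cacc} also bounds $\int|\nabla(\phi\Pi)|^2/\mu$. Testing $-\Delta\theta+V\theta\ge0$ with $\phi^2\Pi^2\theta^{-1-\alpha}$ gives
$$\int\frac{|\beta|^2\phi^2\Pi^2}\mu\le K\int\frac{|\nabla(\phi\Pi)|^2+V\phi^2\Pi^2}\mu .$$
Combining these bounds with Sobolev's inequality, we get
$$\norm{\phi S}_6^2\le K\norm{\nabla(\phi S)}_2^2\le K\norm{S\nabla\phi}_2^2+K\norm V_{L^{3/2}(2B)}\norm{\phi S}_6^2,$$
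where the norms are taken over $2B$. Since $\norm V_{L^{3/2}(2B)}\le K\delta$, the last term is absorbed for small $\delta$.

Take $\phi=\zeta^{5/2}$, where $\zeta$ is a standard cutoff equal to $1$ on $B$. Then
$$\norm{\phi S}_6\le Kr^{-1}\norm{\zeta^{3/2}S}_2\le Kr^{-1}\norm{\phi S}_6^{3/5}\norm S_{L^1(2B)}^{2/5}.$$
Thus $(\fint_BS^6)^{1/6}\le K\fint_{2B}S$. Finally, (T2) and \eqref{good} give
$$\fint_{2B}|\Pi|\le K\Big(\fint_{2B}|\mu E|^{3/2}\Big)^{2/3}\le K\underline\mu^{1/2}\Big(\fint_{2B}\mu|E|^2\Big)^{1/2},$$
so that $\fint_{2B}S\le K(\fint_{2B}\mu|E|^2)^{1/2}$.
\end{proof}

The next lemma is a version of the real-variable argument of Caffarelli and Peral \cite{CP} and Shen \cite{Sh2}. We include its short proof.

\begin{lema}\label{real}
Let $U\ge0$ be continuous on $\T^3$, and let $h\ge0$ be bounded and lower semicontinuous. Suppose that on every dyadic cube $Q$ we have $U\le U_1+U_2$, with $U_1,U_2\ge0$ and
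$$\fint_QU_1\le K\inf_Qh,\qquad\Big(\fint_QU_2^6\Big)^{1/6}\le K\inf_Q\big(M_{12/5}U+h\big).$$
Then $\norm U_m\le K(\norm h_m+\norm U_1)$ for $m=3,4$.
\end{lema}

\begin{proof}
Let $\ell\ge1$, $\Phi=M_{12/5}U+\ell^5h$ and $\tau_0=\inf\Phi$. For $\tau>\tau_0$, the open set $\{\Phi>\tau\}$ is a disjoint union of maximal dyadic cubes. The parent of each of them contains a point where $\Phi\le\tau$. On that parent we use the hypothesis and the inequality $(U-\ell\tau)_+\le U_1+(\ell\tau)^{-5}U_2^6$. Since $U\le\tau$ outside $\{\Phi>\tau\}$, summation gives
$$\int(U-\ell\tau)_+\le K\ell^{-5}\tau\,|\{\Phi>\tau\}|.$$
For $\tau\le\tau_0$ the left side is at most $\norm U_1$. Multiply by $\tau^{m-2}$, integrate in $\tau$, and use $\tau_0\le\norm\Phi_m$. This gives
$$\ell^{1-m}\norm U_m^m\le K\ell^{-5}\norm\Phi_m^m+K\norm\Phi_m^{m-1}\norm U_1 .$$
Now $\norm\Phi_m\le K\norm U_m+\ell^5\norm h_m$ and $m-1<5$. We conclude by fixing $\ell$ large and applying Young's inequality.
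\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\textbf{Step 1: the strain.} We apply Lemma~\ref{real} with
$$U=\mu^{1/m}|D|,\qquad h=M_{12/5}(\mu^{1/m}\dv)+(M\mu)^{1/m}k_*^{1/2}.$$
On a bad cube take $U_1=U$ and $U_2=0$. Then $\fint_QU\le K\inf_Qh$ by \eqref{bad} and H\"older's inequality. In particular $\norm U_1\le K\norm h_m$.

On a good cube, let $\bar\dv=\fint_{2B}\dv$, and let $v\in u+H_0^1(2B)$ solve the Stokes problem
$$\divg(2\mu\,\mathbb Dv)+\nabla\Pi=0,\qquad\divg v=\bar\dv .$$
Put $z=u-v$. By (T2), choose $z_0\in W_0^{1,12/5}(2B)$ with $\divg z_0=\dv-\bar\dv$. The field $z-z_0$ is solenoidal, so
$$\int_{2B}2\mu\,\mathbb Dz:\mathbb D(z-z_0)=-\int_{2B}f\cdot(z-z_0).$$
The inequalities of Korn and Sobolev in $H_0^1(2B)$, together with \eqref{good}, give
\begin{align*}
\fint_{2B}\mu|\mathbb Dz|^2&\le K\fint_{2B}\mu|\nabla z_0|^2+\frac{Kr^2}{\underline\mu}\Big(\fint_{2B}|f|^{6/5}\Big)^{5/3}\\
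&\le K\underline\mu\Big(\Big(\fint_{2B}|\dv|^{12/5}\Big)^{5/6}+\inf_Qk_*\Big)\le K\underline\mu^{1-2/m}\inf_Qh^2 .
\end{align*}
By \eqref{good} we also have $\fint_{2B}\mu|D|^2\le K\underline\mu^{1-2/m}\inf_Q(M_{12/5}U)^2$. Take $U_1=\mu^{1/m}|\mathbb Dz|$ and $U_2=\mu^{1/m}|\mathbb Dv|$. Since $\mu^{1/m}\le\underline\mu^{1/m-1/2}\sqrt\mu$ on $2B$, these two bounds and Lemma~\ref{RH} verify the hypotheses of Lemma~\ref{real}. By the maximal theorem and H\"older's inequality,
\begin{equation}\label{strain}
\int\mu|D|^m\le K\norm h_m^m\le K\cB_m .
\end{equation}

\textbf{Step 2: large scales.} The maximal good cubes $Q_j$ form a finite partition of $[0,1)^3$. Let $\E\varphi$ be the function equal to $\varphi_{Q_j}$ on $Q_j$, and set $W=\E|L|^2$. The parent of $Q_j$ is bad. Hence \eqref{bad} and Korn's inequality give
$$W\le Kk_*+|\E A|^2 .$$
The function $\E A$ is constant on each good cube. A bad cube $Q$ is a union of cubes $Q_j$, so
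$$\fint_Q|\E A-A_Q|\le\fint_Q|A-A_Q|\le K\inf_Qk_*^{1/2}.$$
Therefore $(\E A)^\sharp\le Kk_*^{1/2}$ on $[0,1)^3$. Since $\int A=0$, (T3) with $w=1$ gives
\begin{equation}\label{large}
\norm{\E A}_{2s}^2+\norm W_s\le K\norm k_s\quad(s=s_0,s_3,s_4),\qquad\int\mu|\E A|^m\le K\cB_m .
\end{equation}

\textbf{Step 3: small scales.} Let $D_*(x)$ be the supremum of $(\fint_Q|D|^2)^{1/2}$ over the good cubes containing $x$. On a good cube, \eqref{good} gives $\fint_Q|D|^2\le K\int_Q\mu|D|^2/\int_Q\mu$. The dyadic maximal theorem for the measure $\mu\,dx$ and \eqref{strain} then imply
$$\int\mu D_*^m\le K\cB_m .$$
By (T2) and \eqref{good}, for $x$ in a good cube $Q$ we have $\fint_Q|A-A_Q|\le KD_*(x)$ and
$$\fint_Q|G-G_Q|\le K\Big(\fint_Q\big(\mu|D|+r|f|\big)^{6/5}\Big)^{5/6}\le K\mu(x)\big(D_*+k_*^{1/2}\big)(x).$$
By \eqref{good} and Jensen's inequality, both $\mu$ and $\mu^{-2}$ are admissible weights in (T3) on each $Q_j$. Summing over $j$, we obtain
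\begin{equation}\label{small}
\int\mu|A-\E A|^m\le K\cB_m,\qquad\int\frac{|G-\E G|^3}{\mu^2}\le K\int\mu\big(D_*^3+k_*^{3/2}\big)\le K\cB_3 .
\end{equation}
Now \eqref{key1} follows from \eqref{strain}--\eqref{small}. Finally,
$$\int|G||L|^2\le\Big(\int\frac{|G-\E G|^3}{\mu^2}\Big)^{1/3}\Big(\int\mu|L|^3\Big)^{2/3}+\int|\E G|\,W .$$
Since $\int|\E G|W\le\int|G|W$, this proves \eqref{key2}.
\end{proof}

\section{Estimates for the material derivatives}\label{sec4}

We return to the solution of \eqref{NSF}. By \eqref{ell} and the embedding $H^4\subset C^{2,1/2}$, Proposition~\ref{key} applies for almost every $t$ with
$$k=\varrho\theta^{1-\alpha}\big(|\xi|+R|\dv|\big)+\theta^{\frac{1-3\alpha}2}\varrho|\dot u| .$$
Our aim is to bound
$$Y=1+\int\big(\varrho|\dot u|^2+\varrho\theta\xi^2+P\dv^2\big).$$
Put $\omega=\theta^{1-2\alpha}$ and
\begin{gather*}
I_3=\int\big(\mu|L|^3+|G||L|^2\big),\qquad I_4=\int\lambda|L|^4,\qquad J=\int\frac{G^2H}{\mu^2},\\
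\cR=\Theta^\alpha\norm k_{s_4}^2+\int\varrho^2\theta^{2-3\alpha}G^2 .
\end{gather*}
The quantity $\cR$ collects the terms of lower order. H\"older's inequality and \eqref{key1} give
\begin{equation}\label{I4}
\int\Big(\frac{g^2}\mu+\omega|f|^2\Big)\le\int\mu k^2\le\cR,\qquad I_4\le K\int\lambda\dv^4+C\cR .
\end{equation}

We split $G=G_1+G_2$, where $G_1=\Delta^{-1}\divg f$. By \eqref{ell},
$$G_2=\int G-\Delta^{-1}\divg\divg\big(2\mu(D-\dv\I)\big).$$
By \eqref{energy}, $\norm f_{12/7}\le CY^{1/2}$ and $\norm P_1\le C$. The Sobolev and Calder\'on--Zygmund inequalities therefore give, for each fixed $1<s<\infty$,
\begin{equation}\label{G12}
\norm{G_1}_4\le CY^{1/2},\qquad\norm G_1+\norm{G_2}_s\le C\big(1+\norm{\mu D}_s\big).
\end{equation}

\begin{lema}
We have
\begin{gather}
\Theta^2\le CY,\label{ThY}\\
\int\theta^{2-\alpha}|\beta|^4\le K(\Lambda I_4+\cR),\qquad\int\theta|\beta|^2|L|^2\le K(I_4+\cR).\label{beta}
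\end{gather}
\end{lema}

\begin{proof}
Since $H\ge0$ and $\int H=\int g$, we have $\norm{\Delta\theta}_1\le2\norm g_1\le CY^{1/2}$. The Green function of $\T^3$ lies in $L^n$, so $\norm{\theta-\int\theta}_n\le CY^{1/2}$. The mean of $\theta$ is controlled through $\int\varrho\theta$, as in \eqref{poinc}. This proves \eqref{ThY}.

Let $z=\theta^{1-\alpha/2}$ and $y=|\nabla z|^2/z$. Integration by parts gives
$$\norm y_2^2=\int z^{-1}\divg(|\nabla z|^2\nabla z)\le3\norm y_2\norm{\Delta z}_2 .$$
On the other hand,
$$\Delta z=\Big(1-\frac\alpha2\Big)\frac{g-H}{\sqrt\mu}-\frac\alpha{2-\alpha}\,y,\qquad\frac\alpha{2-\alpha}<\frac13 .$$
Hence $\norm y_2^2\le K\int(H^2+g^2)/\mu\le K(\Lambda I_4+\cR)$, which is the first bound in \eqref{beta}. The second follows from the Cauchy--Schwarz inequality, since $\int\mu|L|^4=I_4/\Lambda$.
\end{proof}

The next lemma controls two correction terms that will appear in our functional.

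\begin{lema}\label{cubic}
Let $X=Y+I_3$. There is $\delta_0=\delta_0(\alpha)>0$ such that
$$I_3\le K\Lambda^{-1}X+CX^{1-\delta_0},\qquad\int\varrho\omega G^2\le CX^{1-\delta_0}.$$
\end{lema}

\begin{proof}
Write $j=1-2\alpha$. Let $s_3'$ be the exponent conjugate to $s_3$, and define $r_0,r_3$ by
$$\frac1{s_3'}=\frac13+\frac{2\alpha}{3n},\qquad\frac1{r_0}=\frac2{s_0}-1=\frac13-4\sigma,\qquad\frac1{r_3}=\frac2{s_3}-1=\frac13-\frac{4\alpha}{3n}.$$
For $0\le\tau\le j$ we have $\varrho\omega=(\varrho\theta)^\tau\varrho^{1-\tau}\theta^{j-\tau}$. Take first $\tau=j$ and use \eqref{c4}. Then take $\tau=\frac j3+\sigma$ and use \eqref{c3} and \eqref{ThY}. We obtain
\begin{equation}\label{w1}
\norm{\varrho\omega}_{r_0}\le C,\qquad\norm{\varrho\omega}_{r_3}\le C\Theta^{\frac{2j}3-\sigma}\le CX^{\frac j3-\frac\sigma2}.
\end{equation}
Since $\int k^2/(\varrho\omega)\le CY$, it follows that
\begin{equation}\label{w2}
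\norm k_{s_0}\le CX^{\frac12},\qquad\norm k_{s_3}\le CX^{\frac{2-\alpha}3-\frac\sigma4}.
\end{equation}

Next, $\norm{\mu D}_{s_3'}\le\Theta^{2\alpha/3}I_3^{1/3}\le CX^{(1+\alpha)/3}$, and $\frac{1+\alpha}3<\frac12$. So \eqref{G12} gives, for some $\delta_0\in(0,\frac\sigma4]$,
\begin{equation}\label{w3}
\norm{G_2}_{s_3'}+\norm{G_1}_1\le CX^{\frac{1+\alpha}3},\qquad\norm{G_1}_3\le\norm{G_1}_1^{1/9}\norm{G_1}_4^{8/9}\le CX^{\frac12-\delta_0}.
\end{equation}
By \eqref{ThY} and \eqref{w1}--\eqref{w3}, each of the quantities
\begin{gather*}
\Theta^\alpha\norm k_{s_3}^{3/2},\qquad\norm{G_1}_3\norm k_{s_0},\qquad\norm{G_2}_{s_3'}\norm k_{s_3},\\
\norm{\varrho\omega}_{r_0}\norm{G_1}_3^2,\qquad\norm{\varrho\omega}_{r_3}\norm{G_2}_{s_3'}^2
\end{gather*}
is at most $CX^{1-\delta_0}$. The last two bound $\int\varrho\omega G^2$. The first three and Proposition~\ref{key} give $I_3\le K\int\mu|\dv|^3+CX^{1-\delta_0}$. Finally,
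$$\Lambda\int\mu|\dv|^3\le\int(P+|G|)\dv^2\le3X .\qedhere$$
\end{proof}

We now turn to the evolution. For symmetric matrices, put
$$\langle E,E'\rangle=2\mu E:E'+\lambda\tr E\tr E' .$$
Thus $H=\langle D,D\rangle$. Define the nonnegative functions
$$Z=\big(\langle\dot D,\dot D\rangle+\xi^2H\big)^{1/2},\qquad b_1=\sqrt\lambda\,|L|^2,\qquad b_2=\frac{|G|\sqrt H}\mu,\qquad b_3=\sqrt\mu\,k .$$
Then $\int b_1^2=I_4$, $\int b_2^2=J$ and $\int b_3^2\le\cR$. Directly from the definitions,
\begin{equation}\label{pt1}
\begin{gathered}
\sqrt\mu\,\big(|\dot D|+|\xi||D|\big)\le Z,\qquad\pi\big(|\xi|+|\dv|\big)\le C\sqrt\mu\,b_3,\\
|G||D|\le\sqrt\mu\,b_2,\qquad|G||\dv|\le\Lambda^{-1}\sqrt\lambda\,b_2 .
\end{gathered}
\end{equation}
We have $\dot\mu=\alpha\mu\xi$ and $\dot P=-(\gamma p+\pi)\dv+\pi\xi$. Hence
\begin{equation}\label{dotS}
\dot\Sigma=2\mu\dot D+\lambda\dot\dv\,\I+\alpha\xi\,\mathbb S+\big((\gamma p+\pi)\dv-\pi\xi\big)\I .
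\end{equation}
Likewise $\dot G=(2\mu+\lambda)(\dot\dv+\alpha\xi\dv)-\dot P$. Since $P\le3\lambda|\dv|+|G|$, it follows that
\begin{equation}\label{pt2}
|\dot\Sigma|+|\dot G|\le\sqrt\lambda\,\big(KZ+K\gamma b_1+K\gamma\Lambda^{-1}b_2+Cb_3\big).
\end{equation}

In the denominator of $\dot\theta^2/\theta$ we replace $\theta$ by a strictly concave function close to it. Put
$$\psi(\theta)=\theta+\varepsilon_1\underline\theta^{\,\sigma}\theta^{1-\sigma},\qquad\eta=\dot\theta/\psi(\theta),$$
where $\varepsilon_1=\varepsilon_1(\alpha)\in(0,1)$ is chosen below. By Proposition~\ref{lowtemp}, both $\psi/\theta$ and $\psi'$ lie in $[1,1+\varepsilon_1]$. Set
\begin{align*}
\cE_1&=\frac12\int\Big(\varrho|\dot u|^2+(\gamma p+\pi)\dv^2+\frac\alpha2\varrho\psi\eta^2+\Sigma:AA^\top\Big),\\
\cD_0&=\int\big(Z^2+\psi|\nabla\eta|^2+|\psi''|\eta^2|\nabla\theta|^2\big).
\end{align*}

\begin{lema}\label{evol}
There is a constant $K_1$, depending only on $\alpha$, such that
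$$\frac d{dt}\cE_1+\frac1{K_1}\cD_0+\frac{\gamma^2}8\int\lambda\dv^4\le K_1\gamma I_4+K_1\Big(1+\frac{\gamma^2}{\Lambda^2}\Big)J+C\cR .$$
\end{lema}

\begin{proof}
For any vector field $\mathbf q$,
\begin{equation}\label{comm}
\partial_t\divg\mathbf q+\divg(u\divg\mathbf q)=\divg(\dot{\mathbf q}+\dv\,\mathbf q-L\mathbf q).
\end{equation}

\textbf{Step 1: the momentum equation.} Apply \eqref{comm} to the rows of $\Sigma$, multiply by $\dot u$, and use $\nabla\dot u=\dot L+L^2$. This gives
$$\frac12\frac d{dt}\int\varrho|\dot u|^2=-\int(\dot D+\dot A+L^2):(\dot\Sigma+\dv\,\Sigma-\Sigma L^\top).$$
The matrices $\Sigma$, $\dot\Sigma$ and $\Sigma D$ are symmetric. So the only term that contains $\dot A$ is
$$\int\dot A:\Sigma A=\frac12\frac d{dt}\int\Sigma:AA^\top-\frac12\int(\dot\Sigma+\dv\,\Sigma):AA^\top .$$
Since $\dot D:A=0$ and $\Sigma:A^3=0$, we also have
\begin{align*}
|\dot D:(\dv\,\Sigma-\Sigma L^\top)|&\le K|\dot D|\big(|G||D|+\mu|L|^2\big),\\
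|L^2:(\dv\,\Sigma-\Sigma L^\top)|=|\Sigma:(\dv\,L^2-L^3)|&\le K|L|^2\big(|G||D|+\mu|L|^2\big).
\end{align*}
Note that $G$ always comes with a factor $|D|$. This is what allows us to estimate it by $b_2$. Using \eqref{pt1} and \eqref{pt2}, we obtain
\begin{equation}\label{m1}
\frac12\frac d{dt}\int\big(\varrho|\dot u|^2+\Sigma:AA^\top\big)+\int\dot D:\dot\Sigma\le\int\mathfrak e .
\end{equation}
Here and below, $\mathfrak e$ stands for an expression of the form
$$\mathfrak e=K(b_1+b_2)(Z+b_1)+K\gamma b_1\big(b_1+\Lambda^{-1}b_2\big)+Cb_3(Z+b_1).$$

By \eqref{dotS},
$$\dot D:\dot\Sigma=\langle\dot D,\dot D\rangle+\alpha\xi\langle D,\dot D\rangle+(\gamma p+\pi)\dv\dot\dv-\pi\xi\dot\dv .$$
Since $\dot p=-\gamma p\dv$ and $\dot\pi=\pi(\xi-\dv)$,
$$\int(\gamma p+\pi)\dv\dot\dv=\frac12\frac d{dt}\int(\gamma p+\pi)\dv^2+\frac{\gamma(\gamma-1)}2\int p\dv^3-\frac12\int\pi\xi\dv^2 .$$
The cubic term is the source of the new dissipation. Indeed, $p=(2\mu+\lambda)\dv-G-\pi$, and therefore
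$$p\dv^3\ge\frac12\lambda\dv^4-\frac{(G^2+\pi^2)\dv^2}\lambda\ge\frac12\lambda\dv^4-\Lambda^{-2}b_2^2-Cb_3^2 .$$
The terms $\pi\xi\dot\dv$ and $\pi\xi\dv^2$ are bounded by $\mathfrak e$. Thus \eqref{m1} becomes
\begin{equation}\label{m2}
\begin{split}
&\frac12\frac d{dt}\int\big(\varrho|\dot u|^2+(\gamma p+\pi)\dv^2+\Sigma:AA^\top\big)+\frac{\gamma^2}8\int\lambda\dv^4\\
&\qquad+\int\big(\langle\dot D,\dot D\rangle+\alpha\xi\langle D,\dot D\rangle\big)\le\int\mathfrak e+\frac{\gamma^2}{\Lambda^2}J+C\cR .
\end{split}
\end{equation}

\textbf{Step 2: the energy equation.} Apply $\partial_t+\divg(u\,\cdot)$ to $\varrho\dot\theta=\Delta\theta+H-\pi\dv$. By \eqref{comm},
$$\varrho\ddot\theta=\divg\big(\nabla\dot\theta+(\dv\I-2D)\nabla\theta\big)+2\langle D,\dot D\rangle+(\alpha\xi+\dv)H-\pi(\xi\dv+\dot\dv).$$
We insert both equations into
$$\frac12\frac d{dt}\int\varrho\psi\eta^2=\int\Big(\eta\,\varrho\ddot\theta-\frac12\psi'\eta^2\,\varrho\dot\theta\Big).$$
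The terms $\Delta\dot\theta$ and $\Delta\theta$ contribute
$$\int\Big(-\nabla\eta\cdot\nabla(\psi\eta)+\frac12\nabla(\psi'\eta^2)\cdot\nabla\theta\Big)=-\int\Big(\psi|\nabla\eta|^2+\frac12|\psi''|\eta^2|\nabla\theta|^2\Big).$$
By \eqref{beta},
$$\Big|\int\nabla\eta\cdot(\dv\I-2D)\nabla\theta\Big|\le\frac12\int\psi|\nabla\eta|^2+K(I_4+\cR).$$
Since $|\eta|\le|\xi|$, we have $|\eta\dv|H\le KZb_1$. By \eqref{pt1}, the terms containing $\pi$ are bounded by $Cb_3Z$. Hence
\begin{equation}\label{h2}
\begin{split}
&\frac12\frac d{dt}\int\varrho\psi\eta^2+\frac12\int\big(\psi|\nabla\eta|^2+|\psi''|\eta^2|\nabla\theta|^2\big)\\
&\qquad+\int\Big(\big(\tfrac12\psi'\eta^2-\alpha\xi\eta\big)H-2\eta\langle D,\dot D\rangle\Big)\le\int\mathfrak e+K\cR .
\end{split}
\end{equation}

\textbf{Step 3: cancellation.} Add $\frac\alpha2$ times \eqref{h2} to \eqref{m2}. The viscous terms on the left add up to
$$\langle\dot D,\dot D\rangle+\alpha(\xi-\eta)\langle D,\dot D\rangle+\frac\alpha2\Big(\frac12\psi'\eta^2-\alpha\xi\eta\Big)H .$$
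This differs by at most $K\varepsilon_1Z^2$ from
$$\langle\dot D,\dot D\rangle+\frac\alpha4(1-2\alpha)\xi^2H .$$
Since $\alpha<\frac12$, we can fix $\varepsilon_1(\alpha)$ so that the sum is at least $K^{-1}Z^2$. By Young's inequality, $\mathfrak e$ is bounded by a small fraction of this term plus
$$K\gamma b_1^2+K(1+\gamma^2\Lambda^{-2})b_2^2+Cb_3^2 .$$
The lemma follows.
\end{proof}

It remains to estimate $J$ and $\cR$. For $J$ we use the energy equation once more, now as a Hardy inequality.

\begin{lema}\label{Jest}
For every $\varepsilon>0$,
$$J\le\frac2{1-2\alpha}\frac d{dt}\int\varrho\omega G^2+KI_4+\varepsilon\cD_0+C_\varepsilon\cR,$$
where $K$ does not depend on $\varepsilon$.
\end{lema}

\begin{proof}
Let $j=1-2\alpha$. By \eqref{flux} and \eqref{ell},
$$\Delta G=\divg F,\qquad-\Delta\omega=j\mu^{-2}(H-g)+2\alpha j\,\omega|\beta|^2 .$$
Testing the first equation with $\omega G$ and using the second, we get
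$$\int\omega|\nabla G|^2+\alpha j\int\omega|\beta|^2G^2+\frac j2J=\frac j2\int\frac{gG^2}{\mu^2}+\int\omega F\cdot(\nabla G+jG\beta).$$
Now $\omega|F|^2\le2\omega|f|^2+K\theta|\beta|^2|L|^2$. So Young's inequality, \eqref{I4} and \eqref{beta} give
$$J\le\int\frac{gG^2}{\mu^2}+K(I_4+\cR).$$
Since $g/\mu^2=j^{-1}\varrho\dot\omega+R\varrho\omega\dv$,
$$\int\frac{gG^2}{\mu^2}=\frac1j\frac d{dt}\int\varrho\omega G^2+\int\varrho\omega G\Big(RG\dv-\frac2j\dot G\Big).$$
By \eqref{pt1} and \eqref{pt2}, the last integral is at most
$$C\int\varrho\omega\sqrt\mu\,|G|\,(Z+b_1+b_2+b_3)\le\frac\varepsilon2\cD_0+I_4+\frac12J+C_\varepsilon\cR,$$
because $\omega^2\mu=\theta^{2-3\alpha}$. This proves the lemma.
\end{proof}

\begin{lema}\label{Rest}
Let $\cD=\cD_0+I_4$ and $S_1=|\dot u|+\theta^{(1-\sigma)/2}|\xi|$. Then
\begin{equation}\label{S1}
\norm{S_1}_6^2+\norm{\nabla\xi}_2^2\le C(\cD+Y),
\end{equation}
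and for every $\varepsilon>0$,
\begin{equation}\label{Rb}
\cR\le\varepsilon\cD+C_\varepsilon\Theta^{1-\sigma}Y .
\end{equation}
\end{lema}

\begin{proof}
We have $\mathbb D\dot u=\dot D+D^2+A^2$. So Korn's inequality on $\T^3$ gives $\norm{\nabla\dot u}_2^2\le C\cD$. Since $|\psi''|$ is a positive multiple of $\theta^{-1-\sigma}$ and $\xi=\psi\eta/\theta$, we also have
$$\norm{\nabla(\theta^{(1-\sigma)/2}\eta)}_2^2+\norm{\nabla\xi}_2^2\le C\cD_0 .$$
Now \eqref{S1} follows from \eqref{poinc}.

Put $S_0=\sqrt\varrho\,(|\dot u|+\sqrt\theta\,|\xi|)$, so that $\norm{S_0}_2^2\le2Y$. Then
$$k^2\le C\varrho^{4/3}\theta^{1-2\alpha+\sigma}S_0^{4/3}S_1^{2/3}+C\varrho^2\theta^{2-5\alpha/2}b_1 .$$
We take the norm in $L^{s_4/2}$, recalling that $2/s_4=1-\alpha/n$. H\"older's inequality applies to the first term by \eqref{c1} and to the second by \eqref{c2}. It gives
$$\Theta^\alpha\norm k_{s_4}^2\le C\Theta^{1-\alpha+\sigma}Y^{2/3}(\cD+Y)^{1/3}+C\Theta^{2-3\alpha/2}\cD^{1/2}.$$

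Next define $s$ by $\frac1s=\frac14+\frac{3\alpha}{4n}$. Then $\norm{\mu D}_s^2\le\Theta^{3\alpha/2}\cD^{1/2}$. By \eqref{c2} we have $2\sigma+\frac{2-3\alpha}n+\frac2s\le1$. Hence \eqref{G12} yields
$$\int\varrho^2\theta^{2-3\alpha}G^2\le C\Theta^{2-3\alpha}\norm G_s^2\le C\Theta^{2-3\alpha}Y+C\Theta^{2-3\alpha/2}\cD^{1/2}.$$
Young's inequality and \eqref{ThY} now give
$$\cR\le\varepsilon\cD+C_\varepsilon\big(\Theta^{\frac32(1-\alpha+\sigma)}+\Theta^{2-3\alpha}\big)Y .$$
Both exponents are at most $1-\sigma$, by \eqref{c1} and \eqref{c2}.
\end{proof}

We can now close the estimate.

\begin{prop}\label{mainest}
There are numbers $\gamma_*$ and $\Lambda_*$, depending only on $\alpha$, such that for $\gamma\ge\gamma_*$ and $\Lambda\ge\Lambda_*$,
\begin{equation}\label{ME}
\sup_{0\le t\le T}(Y+I_3)+\int_0^T\big(\norm L_4^4+\norm\beta_4^4+\norm{\nabla\xi}_2^2+\norm\xi_6^2+\norm{\dot u}_6^2\big)dt\le C .
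\end{equation}
\end{prop}

\begin{proof}
Set
$$\Gamma=1+K_1\Big(1+\frac{\gamma^2}{\Lambda^2}\Big),\qquad\cE=\cE_1-\frac{2\Gamma}{1-2\alpha}\int\varrho\omega G^2 .$$
Add $\Gamma$ times the inequality of Lemma~\ref{Jest}, with $\varepsilon=(2K_1\Gamma)^{-1}$, to that of Lemma~\ref{evol}. Then use the second bound in \eqref{I4}. With a constant $K_2=K_2(\alpha)$, we obtain
$$\frac d{dt}\cE+\frac1{2K_1}\cD_0+\gamma^2\Big(\frac1{K_2}-\frac{K_2}\gamma-\frac{K_2}{\Lambda^2}\Big)I_4\le C\cR .$$
Moreover, $\psi\eta^2\ge\frac12\theta\xi^2$ and $|\int\Sigma:AA^\top|\le KI_3$. So Lemma~\ref{cubic} gives, with $K_3=K_3(\alpha)$,
$$\cE\ge\frac{Y-1}{24}-KI_3-C\int\varrho\omega G^2\ge\Big(\frac1{24}-\frac{K_3}\Lambda\Big)X-CX^{1-\delta_0}.$$

Choose $\gamma_*\ge1/\sigma$ and $\Lambda_*\ge1$ such that
$$\frac{K_2}{\gamma_*}+\frac{K_2}{\Lambda_*^2}\le\frac1{2K_2},\qquad\frac{K_3}{\Lambda_*}\le\frac1{96}.$$
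These numbers depend only on $\alpha$. Then $X\le48(\cE+C)$, and \eqref{Rb} gives
$$\frac d{dt}\cE+\frac1C\cD\le C\Theta^{1-\sigma}(\cE+C).$$
The value $\cE(0)$ is finite for $H^3$ data. By Proposition~\ref{Theta} and Gr\"onwall's inequality,
$$\sup_{t\le T}X+\int_0^T(\cD+\cR)\,dt\le C .$$
Together with \eqref{beta} and \eqref{S1}, this proves \eqref{ME}.
\end{proof}

\section{Upper and lower bounds for the density}\label{sec5}

From now on we assume \eqref{hyp}. We first show that the viscosity oscillates little at small scales, uniformly in time.

\begin{lema}\label{equi}
We have
\begin{equation}\label{equi1}
\sup_{t<T^*}\norm\beta_3\le C,\qquad\lim_{\ell\to\infty}\ \sup_{t<T^*}\norm{(|\beta|-\ell)_+}_3=0 .
\end{equation}
For each $s\in\mathbb R$, the $L^1$ norm and the Muckenhoupt $A_2$ constant of $\theta^s$ are bounded on $[0,T^*)$.
\end{lema}

\begin{proof}
Since $\dot\beta=\nabla\xi-L^\top\beta$, for $\ell\ge0$ we have
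$$\frac d{dt}\int(|\beta|-\ell)_+^3\le K\int_{\{|\beta|>\ell\}}\big(|\beta|^4+|\nabla\xi|^2+|L|^4\big).$$
By \eqref{ME}, the integrand belongs to $L^1(\T^3\times(0,T^*))$. Taking $\ell=0$ gives the first statement in \eqref{equi1}. Dominated convergence gives the second.

Trudinger's inequality in $W^{1,3}$ \cite[Section 7.8]{GT} now shows that
$$\fint_B\exp\big(|s|\,|\log\theta-(\log\theta)_B|\big)\le C_s$$
for all balls $B$ of radius at most $1$. This is the $A_2$ bound. It also gives the $L^1$ bound, because $\theta\ge\underline\theta$ and $\Theta\le C$.
\end{proof}

\begin{lema}\label{Lp}
Let $2\le l<\infty$, $l_*=\frac{3l}{3+l}$, $0\le\tau\le1$ and $\varepsilon>0$. With constants that may depend on $l,\tau,\varepsilon$,
\begin{align}
\norm{\mu^{-\tau}G}_l&\le\varepsilon\norm{\mu^{-\tau}P}_l+C\big(1+\norm f_{l_*}\big),\label{Lp1}\\
\norm{\mu^{1-\tau}L}_l&\le C\big(1+\norm{\mu^{-\tau}P}_l+\norm f_{l_*}\big).\label{Lp2}
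\end{align}
\end{lema}

\begin{proof}
Put $\tilde G=\mu^{-\tau}G$, $\Omega=\mu^{1-\tau}\curl u$ and $U=|\tilde G|+\mu^{1-\tau}|L|$. By \eqref{energy} and \eqref{ME}, $\norm U_1\le C$. Equation \eqref{flux} gives
$$|\nabla\tilde G-\curl\Omega|+|\divg\Omega|\le C\big(|f|+|\beta|U\big).$$
We use the Helmholtz decomposition in $L^{l_*}$ and Sobolev's inequality. For any $\ell>0$,
$$\norm{\tilde G}_l+\norm\Omega_l\le C\big(1+\norm f_{l_*}+\norm{(|\beta|-\ell)_+}_3\norm U_l+\ell\norm U_{l_*}\big).$$
By \eqref{equi1} and interpolation between $L^1$ and $L^l$, for every $\varepsilon'>0$ we get
\begin{equation}\label{Lp3}
\norm{\tilde G}_l+\norm\Omega_l\le\varepsilon'\norm U_l+C_{\varepsilon'}\big(1+\norm f_{l_*}\big).
\end{equation}
The matrix $L$ is obtained from $\dv$ and $\curl u$ by Calder\'on--Zygmund operators. These are bounded on $L^l$ with an $A_2$ weight \cite{CF}. Since $\mu|\dv|\le|G|+P$, Lemma~\ref{equi} gives
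$$\norm U_l\le C\big(\norm{\tilde G}_l+\norm\Omega_l+\norm{\mu^{-\tau}P}_l\big).$$
Combining this with \eqref{Lp3} for small $\varepsilon'$ proves both bounds.
\end{proof}

Let
$$\chi(t)=1+\norm{\dot u}_6+\norm\xi_6 .$$
By \eqref{ME}, $\chi\in L^2(0,T^*)$. Since $\varrho$ is bounded in $L^{20}$, \eqref{ME} and Lemma~\ref{equi} give
\begin{equation}\label{fg}
\norm f_{15/8}+\norm g_{15/8}+\norm\pi_5\le C,\qquad\norm f_4\le C\chi .
\end{equation}

\begin{prop}\label{dens}
We have $C^{-1}\le\varrho,\theta\le C$ on $\T^3\times[0,T]$, and
\begin{equation}\label{divcurl}
\norm\dv_\infty+\norm{\curl u}_\infty\le C\chi .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: the pressure is bounded in $L^4$.} Let $y=\norm{\mu^{-1/5}p}_5$. By \eqref{Lp1} with $l=5$ and $\tau=\frac15$, and by \eqref{fg},
$$\norm{\mu^{-1/5}G}_5\le\tfrac12y+C .$$
Since $(2+\Lambda)\mu\dv\ge p+G$,
$$\frac d{dt}\int p^4=-(4\gamma-1)\int p^4\dv\le-\frac{4\gamma-1}{2+\Lambda}\,y^4\big(y-\norm{\mu^{-1/5}G}_5\big)\le C .$$
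Hence $\norm P_4\le C$.

\textbf{Step 2: the temperature is bounded.} By \eqref{Lp2} with $l=4$ and $\tau=\frac12$, we have $\norm H_2\le C$. So \eqref{ell} and \eqref{fg} bound $\theta$ in $W^{2,15/8}$. By Sobolev's inequality,
$$\norm\theta_\infty+\norm{\nabla\theta}_5\le C .$$

\textbf{Step 3: the density.} We now have $\norm P_{20}\le C(1+\norm p_\infty^{4/5})$. Also $\divg(\mu\curl u)=\nabla\mu\cdot\curl u$. We apply the $L^4$ estimate to \eqref{flux}, and then \eqref{Lp2} with $l=20$. This gives
\begin{equation}\label{Ginf}
\norm G_\infty+\norm{\mu\curl u}_\infty\le C\big(1+\norm f_4+\norm{\nabla\theta}_5\norm L_{20}\big)\le C\big(\chi+\norm p_\infty^{4/5}\big).
\end{equation}
At a point where $\varrho(\cdot,t)$ attains its maximum,
$$\partial_t\log\varrho=-\dv\le\frac{\norm G_\infty-\norm p_\infty}{2\mu+\lambda}\le C\chi .$$
Thus $\frac d{dt}\log\norm\varrho_\infty\le C\chi$ for almost every $t$, and so $\varrho\le C$. Now \eqref{Ginf} gives \eqref{divcurl}. Integrating $\dot\varrho=-\varrho\dv$ along particle paths, we obtain $\varrho\ge C^{-1}$.
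\end{proof}

\section{High-order estimates}\label{sec6}

The remaining arguments are classical. Let $\mathcal L=\Delta+(1+\Lambda)\nabla\divg$.

\begin{prop}\label{W16}
For almost every $t\in[0,T]$,
$$\norm{(\varrho,u,\theta)}_{W^{1,6}}\le C,\qquad\norm{(u,\theta)}_{W^{2,6}}\le C\chi .$$
\end{prop}

\begin{proof}
By Proposition~\ref{dens} and \eqref{ME}, $\norm f_2+\norm g_2\le C$. So \eqref{Lp2} gives
$$\norm L_6\le C,\qquad\norm L_{12}\le C\big(1+\norm f_{12/5}\big)\le C\chi^{1/4}.$$
With \eqref{poinc}, this bounds $u$ in $W^{1,6}$. The equation $-\Delta\theta=H-g$ then gives $\norm\theta_{H^2}\le C$ and $\norm\theta_{W^{2,6}}\le C\chi$. From
$$\mu\mathcal Lu=f+\nabla P-(2D+\Lambda\dv\I)\nabla\mu$$
we get
\begin{equation}\label{D2u}
\norm{\nabla^2u}_6\le C\big(\chi+\norm{\nabla\varrho}_6\big).
\end{equation}

As in Huang, Li and Xin \cite{HLX}, we use the Beale--Kato--Majda type inequality
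$$\norm L_\infty\le C\big(\norm\dv_\infty+\norm{\curl u}_\infty\big)\log\big(e+\norm{\nabla^2u}_6\big)+C\norm L_2+C .$$
The continuity equation gives
$$\frac d{dt}\norm{\nabla\varrho}_6\le C\norm L_\infty\norm{\nabla\varrho}_6+C\norm{\nabla^2u}_6 .$$
By \eqref{divcurl} and \eqref{D2u}, the function $y=\log(e+\norm{\nabla\varrho}_6)$ therefore satisfies $y'\le C\chi^2y$. Hence $\norm{\nabla\varrho}_6\le C$, and \eqref{D2u} completes the proof.
\end{proof}

\begin{prop}\label{H3}
We have $\displaystyle\sup_{0\le t\le T}\norm{(\varrho,u,\theta)}_{H^3}^2+\int_0^T\norm{(u,\theta)}_{H^4}^2\,dt\le C$.
\end{prop}

\begin{proof}
Write $\mathbf v=(u,\theta)$, $\mathbf U=(\varrho,u,\theta)$ and $y=1+\norm{\nabla^3\mathbf U}_2$. The equations for $\mathbf v$ have the form
\begin{equation}\label{par}
u_t=a_1\mathcal Lu+r_1,\qquad\theta_t=a_2\Delta\theta+r_2,
\end{equation}
with $a_1=\mu/\varrho$ and $a_2=1/\varrho$. Each $r_i$ is a sum of terms $\Phi(\mathbf U)\nabla\mathbf U$ and $\Phi(\mathbf U)\nabla\mathbf v\nabla\mathbf v$. The functions $\Phi$ are smooth on a fixed compact set that contains the range of $\mathbf U$. For any such $\Phi$, Proposition~\ref{W16} gives $\norm{\nabla\Phi(\mathbf U)}_6\le C$ and $\norm{\nabla^2\Phi(\mathbf U)}_6\le Cy$. By the Leibniz rule, $\norm{\nabla^2r_i}_2\le C\chi y$. Similarly,
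\begin{align*}
\norm{[\nabla^2,a_i]\nabla^2\mathbf v}_2&\le C\norm{\nabla^2a_i}_6\norm{\nabla^2\mathbf v}_3+C\norm{\nabla a_i}_6\norm{\nabla^3\mathbf v}_3\\
&\le C\chi y+Cy^{1/2}\norm{\nabla^4\mathbf v}_2^{1/2}.
\end{align*}
Apply $\nabla^2$ to \eqref{par}, and multiply the two equations by $-\nabla^2\mathcal Lu$ and $-\nabla^2\Delta\theta$. Since $a_i\ge C^{-1}$, we obtain
$$\frac d{dt}\Big(\norm{\nabla^3\mathbf v}_2^2+(1+\Lambda)\norm{\nabla^2\dv}_2^2\Big)+\frac1C\norm{\nabla^4\mathbf v}_2^2\le C\chi^2y^2 .$$
Applying $\nabla^3$ to the continuity equation gives
\begin{align*}
\frac d{dt}\norm{\nabla^3\varrho}_2^2&\le Cy\big(\norm L_\infty y+\norm{\nabla^2u}_3\norm{\nabla^2\varrho}_6+\norm{\nabla\varrho}_6\norm{\nabla^3u}_3+\norm{\nabla^4u}_2\big)\\
&\le C\chi y^2+Cy\norm{\nabla^4u}_2 .
\end{align*}
We add these two inequalities, and conclude by the inequalities of Young and Gr\"onwall.
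\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec7}

Let $N=3$, and take $\gamma_*$ and $\Lambda_*$ from Proposition~\ref{mainest}. Suppose that $T^*<\infty$. By Propositions~\ref{lowtemp}, \ref{dens} and~\ref{H3}, the solution is bounded in $H^3$ on $[0,T^*)$, and $\varrho$ and $\theta$ stay away from zero there. The local theory, applied at a time close to $T^*$, extends the solution beyond $T^*$. This contradicts maximality, so $T^*=\infty$. Uniqueness and \eqref{class} follow from the local theory.

For $N=2$, regard the data as functions on $\T^3$ that do not depend on $x_3$ and have zero third velocity component. The system is invariant under translations and reflections in $x_3$. By uniqueness, the global three-dimensional solution keeps this form. It is therefore the required solution on $\T^2$. \qed

\end{document}
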